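# Kakutani's theorem for fractional Brownian motion, stochastic heat equations and SLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the probability of hitting a compact set is comparable to a Riesz or logarithmic capacity for fractional Brownian motion, for nonlinear systems of stochastic heat equations, and for SLE$_\kappa$ with $\kappa<8$. This characterizes the compact polar sets in all three cases. The earlier upper bounds were in terms of Hausdorff measure. The proof extends the stopping argument behind the multi-point Green's functions of SLE to the first visit to an arbitrary set.

## 1. Introduction

Let $k_\beta(r)=r^{-\beta}$ for $\beta>0$, and let $k_0(r)=1+\log^+(1/r)$. For compact $A\subset\mathbb R^d$ put
$$I_\beta(\mu)=\iint k_\beta(|x-y|)\,\mu(dx)\mu(dy),\qquad \operatorname{Cap}_\beta(A)=\Big(\inf_\mu I_\beta(\mu)\Big)^{-1},$$
where the infimum is over probability measures on $A$.

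Kakutani's theorem says that Brownian motion in $\mathbb R^d$, $d\ge2$, hits $A$ with positive probability if and only if $\operatorname{Cap}_{d-2}(A)>0$. Lower bounds by capacity follow from second moments and hold widely. Upper bounds by capacity have relied on the Markov property or a multiparameter version of it, as for the Brownian sheet [KS] and hyperbolic SPDEs [DN].

### Best previous results

**Gaussian fields.** For $N$-parameter fractional Brownian motion in $\mathbb R^d$ with index $H$ and $\beta=d-N/H$, it is known that
$$c\operatorname{Cap}_\beta(A)\le \mathbb P(X(I)\cap A\neq\emptyset)\le C\,\mathcal H^\beta(A).$$
This goes back to Testard and to Xiao [X1]; see [X2, BLX] for anisotropic fields. Whether $\mathcal H^\beta$ can be replaced by $\operatorname{Cap}_\beta$ is a long-standing question. Polarity in critical cases is known for points when $\beta=0$ [T, DMX1, P1], and for sets satisfying a Minkowski-type volume bound [LSXY].

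**Nonlinear heat equations.** Dalang, Khoshnevisan and Nualart [DKN] proved a lower bound by $\operatorname{Cap}_{d-6+\eta}$ and an upper bound by $\mathcal H^{d-6-\eta}$. Dalang and Pu [DP] removed $\eta$ from the lower bound. An upper bound by $\mathcal H^{d-6}$, for equations on the line, is in [DNP]. For $d=6$, almost every point is polar [DMX2], and the preprint [P2] addresses all points.

**SLE.** The one- and two-point estimates [B, LW, RZ] give a lower bound by $\operatorname{Cap}_{1-\kappa/8}$ and an upper bound by $\mathcal H^{1-\kappa/8}$.

### New results

The upper bounds in the next three theorems are new. The implied constants do not depend on $A$, and all rectangles are nondegenerate.

**Theorem 1.** Let $X:\mathbb R^N\to\mathbb R^d$ be fractional Brownian motion with index $H\in(0,1)$, and suppose $\beta=d-N/H\ge0$. Fix a compact rectangle $I\subset\mathbb R^N\setminus\{0\}$ and $M<\infty$. For all compact $A\subset[-M,M]^d$,
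$$\mathbb P(X(I)\cap A\ne\emptyset)\asymp\operatorname{Cap}_\beta(A).$$

Theorem 7 extends this to a class of anisotropic Gaussian fields.

Next let $X(s,x)\in\mathbb R^d$ solve
$$\partial_sX=\partial_x^2X+b(X)+\sigma(X)\dot W,\qquad s>0,\quad x\in[0,1],\tag{1}$$
with Neumann boundary conditions and $X(0,\cdot)=0$. Here $\dot W$ is $d$-dimensional space-time white noise. As in [DKN], the functions $b,\sigma$ and all their derivatives are bounded, and the $d\times d$ matrix $\sigma$ satisfies $|\sigma(z)e|\ge c|e|$ for all $z,e$.

**Theorem 2.** Let $d\ge6$. Fix a compact rectangle $I\subset(0,\infty)\times(0,1)$ and $M<\infty$. For all compact $A\subset[-M,M]^d$,
$$\mathbb P(X(I)\cap A\ne\emptyset)\asymp\operatorname{Cap}_{d-6}(A).$$

In the critical dimensions $d=N/H$ and $d=6$, a ball of small radius $r$ is therefore hit with probability comparable to $1/\log(1/r)$. In lower dimensions, points are known to be hit.

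**Theorem 3.** Let $\gamma$ be chordal SLE$_\kappa$ from $0$ to $\infty$ in the upper half-plane $\mathbb H$, with $0<\kappa<8$. Fix a compact set $D\subset\mathbb H$. For all compact $A\subset D$,
$$\mathbb P(\gamma\cap A\neq\emptyset)\asymp\operatorname{Cap}_{1-\kappa/8}(A).$$

**Corollary 4.** For independent such curves $\gamma_1,\dots,\gamma_n$ with parameters $\kappa_i$, and compact $A\subset D$,
$$\mathbb P(\gamma_1\cap\dots\cap\gamma_n\cap A\ne\emptyset)\asymp \operatorname{Cap}_{\sum_i(1-\kappa_i/8)}(A).$$
In particular, the curves share a point of $\mathbb H$ with positive probability if and only if $\sum_i(1-\kappa_i/8)<2$.

### Method

Rezaei and Zhan [RZ], following Beffara [B] and Lawler and Werness [LW], construct multi-point Green's functions in two steps. They stop the curve at the first target and express later visits through the conditional Green's function. They then discard badly shaped pasts, using estimates that keep the full cost of reaching the target and gain an extra small factor [RZ, Theorem 3.1 and Lemma 3.2].

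We apply these two steps at the first visit to $A$. As in the Markov case [BPP], the aim is to bound the energy of the hitting distribution. The difficulty is that conditioning on a *first* visit can bias the past in an unknown way. Lemma 5 shows that this bias spoils too few scales to matter.

## 2. An energy lemma

Fix $\beta\ge0$ and a half-open cube $Q_0\subset\mathbb R^d$ of side $2^{-k_0}\le 1$. Below, $Q$ ranges over the dyadic subcubes of $Q_0$, and $\ell(Q)$ is the side length.

Let $\xi$ be a random point of a compact set $A\subset Q_0$, defined on an event $E$. Statements involving $\xi$ include the event $E$. Set
$$\nu=\mathbb P(\xi\in\cdot),\qquad |\nu|=\mathbb P(E),\qquad a(Q)=\nu(Q)\,\ell(Q)^{-\beta}.$$
Call a chain $Q_1\supsetneq\dots\supsetneq Q_n$ *balanced* if $0<\max_i a(Q_i)\le2\min_i a(Q_i)$.

**Lemma 5.** Fix $C_0,\delta>0$. Suppose that for every $L\ge k_0$ there are random weights $w(Q)\in[0,1]$ such that the following hold for the cubes of side at least $2^{-L}$:

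- **(a)** $a(Q)\le C_0$.
- **(b)** $\mathbb E\sum_{Q\ni\xi}a(Q)w(Q)\le C_0|\nu|$.
- **(c)** For every balanced chain,
$$\mathbb P\Big(\xi\in Q_n,\ \sum_{i=1}^n w(Q_i)<\delta n\Big)\le C_0\,\ell(Q_n)^\beta e^{-\delta n}.$$

Then $\mathbb P(E)\le C\operatorname{Cap}_\beta(A)$, where $C$ depends only on $C_0,\delta,\beta,d,k_0$.

*Proof.* Assume $|\nu|>0$. Fix $L$, and consider only cubes of positive mass and side at least $2^{-L}$.

Say that $Q$ has *level* $j\ge0$ if $2^{-j-1}<a(Q)/C_0\le2^{-j}$. The cubes that contain $Q$ and have the same level as $Q$ form a balanced chain ending at $Q$. Call its length $n$ the *rank* of $Q$. Cubes with the same level and rank are disjoint. Call $Q$ *deficient* if the weights on its chain sum to less than $\delta n$.

We split the right side of
$$\sum_Q\nu(Q)^2\ell(Q)^{-\beta}=\mathbb E\sum_{Q\ni\xi}a(Q)\tag{2}$$
according to whether $Q$ is deficient.

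Suppose $\xi$ lies in exactly $m\ge1$ non-deficient cubes of level $j$. The smallest of them has rank at least $m$. So the weights of the level-$j$ cubes containing $\xi$ sum to at least $\delta m$. The non-deficient cubes therefore contribute at most
$$\frac2\delta\,\mathbb E\sum_{Q\ni\xi}a(Q)w(Q)\le \frac{2C_0}\delta|\nu|.$$

Now let $Q$ have level $j$ and rank $n$. Bounding the probability either by $\nu(Q)$ or by (c) gives
$$a(Q)\,\mathbb P(\xi\in Q,\ Q\text{ deficient})\le C_0\,\nu(Q)\min(2^{-j},e^{-\delta n}).$$
By disjointness, the deficient cubes contribute at most
$$C_0|\nu|\sum_{j,n}\min(2^{-j},e^{-\delta n})\le C|\nu|.$$
Letting $L\to\infty$, the sum (2) over all dyadic cubes is at most $C|\nu|$.

For $x,y\in Q_0$ we have $k_\beta(|x-y|)\le C\sum_{k\ge k_0}2^{k\beta}\mathbf 1\{|x-y|_\infty\le2^{-k}\}$. Moreover,
$$(\nu\otimes\nu)\{|x-y|_\infty\le2^{-k}\}\le3^d\sum_{\ell(Q)=2^{-k}}\nu(Q)^2.$$
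Hence $I_\beta(\nu)\le C|\nu|$, and $\operatorname{Cap}_\beta(A)\ge|\nu|^2/I_\beta(\nu)\ge|\nu|/C$. ∎

In proving upper bounds we may assume that $A$ lies in a cube $Q_0$ of any fixed small size. Indeed, $A$ is a union of boundedly many such compact pieces, and capacity is monotone.

## 3. A criterion for random fields

Fix $H_1,\dots,H_N\in(0,1)$ and put
$$\rho(s,t)=\max_j|s_j-t_j|^{H_j},\qquad q=\sum_jH_j^{-1},\qquad h_k=2^{-k/H_1}.$$
Let $I\subset I'\subset J$ be compact rectangles, each in the interior of the next. Let $X:J\to\mathbb R^d$ be a continuous random field. Let $(\mathcal F_u)$ be a filtration for which $X(t)$ is $\mathcal F_{t_1}$-measurable. Write $t^u=(u,t_2,\dots,t_N)$.

We measure the oscillation of a function $f$ at scale $k$ by
$$O_k(f,t)=\sup_{s\in J}\frac{2^k|f(s)-f(t)|}{(1+2^k\rho(s,t))^2}.$$
If $\rho(t,t')\le2^{-k}$, the triangle inequality gives
$$|f(t')-f(t)|\le4\cdot2^{-k}O_k(f,t),\qquad O_k(f,t')\le8\,O_k(f,t).\tag{3}$$

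Consider the following three conditions.

**(F1)** The vectors $X(t)$, $t\in I'$, have uniformly bounded densities.

**(F2)** For each $M$ there are $K,C,c>0$ with the following property. For all large $m$, all $t\in I$ and $|z|\le M$, and all $\mathcal K\subset\{1,\dots,m\}$ of size $n\ge0$,
$$\mathbb P\Big(|X(t)-z|\le4d\,2^{-m}(1+O_m(X,t)),\ \sum_{k\in\mathcal K}O_k(X,t)\ge Kn\Big)\le C2^{-md}e^{-cn}.$$

**(F3)** For each $K$ there is $c>0$ with the following property. Let $k$ be large, $t\in I'$, and $h_k\le t_1-u\le2h_k$. On the event
$$\big\{\mathbb P(O_k(X,t^u)\le K\mid\mathcal F_u)\ge1/8\big\},$$
the conditional law of $X(t)$ given $\mathcal F_u$ dominates $c2^{kd}$ times Lebesgue measure on the ball $B(X(t^u),K2^{-k})$.

**Proposition 6.** If (F1)–(F3) hold and $\beta=d-q\ge0$, then $\mathbb P(X(I)\cap A\neq\emptyset)\le C\operatorname{Cap}_\beta(A)$ for all compact $A$ in a fixed bounded set.

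*Proof.* Take $K$ from (F2), and then assume $A\subset Q_0$ with $k_0$ large. On $E=\{X(I)\cap A\ne\emptyset\}$, let $T$ be the lexicographically first point of $I\cap X^{-1}(A)$, and let $\xi=X(T)$.

Fix $L$. Let $U$ be the least multiple of $h_L$ that is at least $T_1$, with $U=\infty$ off $E$. Then $U$ is a stopping time with finitely many values, and $E,T,\xi$ are $\mathcal F_U$-measurable.

Call a scale $k\in[k_0,L]$ *good* if $O_k(X,T)\le16K$. Give each cube of side $2^{-k}$ the weight
$$w_k=\mathbf 1\{\mathbb P(k\text{ is good}\mid\mathcal F_U)\ge1/8\}.$$
We check the hypotheses of Lemma 5.

*Conditions (a) and (c).* Let $Q$ have side $2^{-m}$ and centre $z$. Choose a $2^{-m}$-net of $(I,\rho)$ with at most $C2^{mq}$ points. If $\xi\in Q$, then by (3) the first inequality in (F2) holds at a net point $t$ within distance $2^{-m}$ of $T$. A union bound with $n=0$ gives (a).

Let $\mathcal K$ be the set of scales of a chain of length $n$ ending at $Q$. If $\sum_{k\in\mathcal K}w_k<n/8$, then the conditional mean, given $\mathcal F_U$, of the number of good scales in $\mathcal K$ is at most $n/4$. Markov's inequality gives
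$$\mathbb P\Big(\xi\in Q,\ \sum_{\mathcal K}w_k<\frac n8\Big)\le2\,\mathbb P\Big(\xi\in Q,\text{ at least }\frac n2\text{ scales in }\mathcal K\text{ are not good}\Big).$$
On the last event, (3) gives $\sum_{\mathcal K}O_k(X,t)\ge Kn$ at the same net point $t$. So (F2) bounds the probability by $C2^{-m\beta}e^{-cn}$. This is (c).

*Condition (b).* Let $f=\sum_{\ell(Q)=2^{-L}}2^{Ld}\nu(Q)\mathbf 1_Q$. By (F1),
$$\mathbb E\int_{I'}f(X(t))\,dt\le C|\nu|.\tag{4}$$
On $E$, define for $k_0\le k\le L$ the boxes
$$R_k=\{t:\ h_k\le t_1-U<2h_k,\ \ |t_j-T_j|\le2^{-k/H_j}\text{ for }j\ge2\}.$$
They are disjoint, lie in $I'$, and have volume at least $2^{-kq}$. Let $Q_k(\xi)$ be the cube of side $2^{-k}$ containing $\xi$.

Fix $t,u,k$ and work on the $\mathcal F_u$-measurable event $\{U=u,\ t\in R_k,\ w_k=1\}$. There $\rho(t^u,T)\le2^{-k}$. By (3), if $k$ is good then
$$O_k(X,t^u)\le128K,\qquad |X(t^u)-\xi|\le64K2^{-k}.$$
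The second inequality is $\mathcal F_u$-measurable and has positive conditional probability, so it holds almost surely on our event. Applying (F3) with the constant $128K+\sqrt d$ gives
$$\mathbb E[f(X(t))\mid\mathcal F_u]\ge c2^{kd}\int_{Q_k(\xi)}f=c2^{kd}\nu(Q_k(\xi)).$$
Take expectations, sum over $u$ and $k$, and integrate over $t$. The left side of (4) is then at least
$$c\,\mathbb E\Big[\mathbf 1_E\sum_kw_k2^{k\beta}\nu(Q_k(\xi))\Big].$$
This is (b), and Lemma 5 applies. ∎

## 4. Gaussian fields

Let the coordinates of $X$ be independent copies of a continuous centred Gaussian field $V$ on $J$. Consider the following conditions.

**(G1)** $\operatorname{Var}V(t)\ge c$. Moreover, for some $\theta\in(0,1]$, whenever $\rho(s,t)\le\rho(s',t)$,
$$\big|\mathbb E[(V(s)-V(t))(V(s')-V(t))]\big|\le C\rho(s,t)^{1+\theta}\rho(s',t)^{1-\theta}.$$

**(G2)** $\operatorname{Var}(V(t)\mid V(s):s_1\le u)\ge c(t_1-u)^{2H_1}$ whenever $t,t^u\in J$ and $u<t_1$.

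**Theorem 7.** Assume (G1), (G2) and $d\ge q$. Then $\mathbb P(X(I)\cap A\ne\emptyset)\le C\operatorname{Cap}_{d-q}(A)$ for compact $A\subset[-M,M]^d$. If also $\operatorname{Var}(V(t)\mid V(s))\ge c\rho(s,t)^2$, the two sides are comparable.

The lower bound in the last sentence is [BLX, Theorem 2.1]. For the upper bound we need a concentration estimate across scales. The use of nearly independent scales in hitting problems goes back to Talagrand [T].

**Lemma 8.** Assume (G1) and fix $t\in J$. Let $Y$ be a continuous field such that
$$\mathbb Ee^{\Lambda(Y)}\le e^{C_1\operatorname{Var}\Lambda(X)}$$
for every finite sum $\Lambda(f)=\sum_ie_i\cdot(f(s_i)-f(t))$ with $e_i\in\mathbb R^d$. Then for every $\mathcal K\subset\mathbb N$ of size $n\ge1$ and every $x\ge1$,
$$\mathbb P\Big(\sum_{k\in\mathcal K}O_k(Y,t)\ge Cxn\Big)\le2e^{-x^2n},\tag{5}$$
where $C$ does not depend on $t$, $\mathcal K$ or $x$.

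*Proof.* The sum $\sum_{\mathcal K}O_k(f,t)$ is the supremum of
$$\Lambda(f)=\sum_{k\in\mathcal K}\frac{2^k\,e_k\cdot(f(s_k)-f(t))}{(1+2^kr_k)^2},\qquad r_k=\rho(s_k,t),$$
over $|e_k|\le1$ and $s_k\in J\setminus\{t\}$.

Dudley's bound gives $\mathbb E\sup_{\rho(s,t)\le r}|X(s)-X(t)|\le Cr$. Summing over dyadic shells gives $\mathbb EO_k(X,t)\le C$. Thus $\mathbb E\sup_\Lambda\Lambda(X)\le Cn$.

Write $\langle a\rangle=\min(a,1/a)$, and note that $\langle a\rangle\langle b\rangle\le\langle ab\rangle$. By (G1), the covariance of the $k$th and $l$th terms of $\Lambda(X)$ is at most
$$C\langle2^kr_k\rangle\,\langle r_l/r_k\rangle^\theta\,\langle2^lr_l\rangle\le C2^{-\theta|k-l|}.$$
Hence $\operatorname{Var}\Lambda(X)\le Cn$.

The process $\Lambda(Y)$ has sub-Gaussian increments in the canonical metric of $\Lambda(X)$. Talagrand's comparison theorem [V, Theorems 8.5.5 and 8.6.1] states that, with probability at least $1-2e^{-v^2}$,
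$$\sup_\Lambda\Lambda(Y)\le C\Big(\mathbb E\sup_\Lambda\Lambda(X)+v\sup_\Lambda\sqrt{\operatorname{Var}\Lambda(X)}\Big).$$
Take $v=x\sqrt n$. ∎

*Proof of Theorem 7.* We verify (F1)–(F3) with $\mathcal F_u$ generated by $\{X(s):s_1\le u\}$. Condition (F1) is immediate.

For (F2), write $X(s)=\varphi(s)X(t)+Y(s)$, where $\varphi$ is deterministic and $Y$ is independent of $X(t)$. By (G1), $|\varphi(s)-1|\le C\rho(s,t)$. Therefore
$$O_k(X,t)\le O_k(Y,t)+C|X(t)|.$$
For large $m$, the first inequality in (F2) then forces $|X(t)|\le C(1+2^{-m}O_m(Y,t))$. Since $n2^{-m}\le1$, the event in (F2) implies
$$|X(t)-z|\le C2^{-m}(1+O_m(Y,t)),\qquad \sum_{k\in\mathcal K\cup\{m\}}O_k(Y,t)\ge(K/C-1)n.$$
Let $B$ be the event that the second inequality holds. Conditioning on $Y$ bounds the probability by
$$C2^{-md}\,\mathbb E[(1+O_m(Y,t))^d;B].$$
Lemma 8 applies to $Y$ because $\operatorname{Var}\Lambda(Y)\le\operatorname{Var}\Lambda(X)$. For $K$ large, (F2) follows from (5) and Cauchy–Schwarz.

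For (F3), the conditional law of $X(t)$ is Gaussian with some mean $\mu$ and covariance $v\,\mathrm{Id}$. By (G1) and (G2), $v\asymp4^{-k}$. On the event in (F3), this law gives mass at least $1/8$ to $B(X(t^u),9K2^{-k})$. Chebyshev's inequality gives $|\mu-X(t^u)|\le C2^{-k}$, and the lower bound on the density follows. ∎

*Proof of Theorem 1.* Here $V(0)=0$ and $\mathbb E(V(s)-V(t))^2=|s-t|^{2H}$. Take all $H_j=H$, and choose $J$ with $0\notin J$. The covariance in (G1) equals
$$\tfrac12\big(|s-t|^{2H}+|s'-t|^{2H}-|s-s'|^{2H}\big).$$
It is $O(|s-t|^{2H})$ if $H\le\frac12$, and $O(|s-t|\,|s'-t|^{2H-1})$ if $H>\frac12$. So (G1) holds with $\theta=\min(1,H^{-1}-1)$.

Both conditional variance bounds follow from Pitt's estimate [Pi]:
$$\operatorname{Var}(V(t)\mid V(s):|s-t|\ge r)\ge cr^{2H},\qquad 0<r\le|t|.\qquad∎$$

## 5. Nonlinear stochastic heat equations

The lower bound in Theorem 2 is [DP, Theorem 1.5 and Remark 1.4]. For the upper bound we apply Proposition 6 with $(H_1,H_2)=(\frac14,\frac12)$, so that $q=6$. We take $J=[s_0,s_1]\times[0,1]$ with $s_0>0$, and use the filtration of the noise.

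Let $p_r(x,y)$ be the Neumann heat kernel. For $r$ in a bounded interval, the method of images gives
$$p_r(x,y)\le Cr^{-1/2},\qquad p_r(x,x)\ge cr^{-1/2},$$
$$\int p_r(x,y)|x-y|^2dy\le Cr,\qquad\int_0^r|\partial_xp_{r'}(x,y)|\,dr'\le C.\tag{6}$$

We use standard Malliavin calculus [N], with derivative $D$, Sobolev norms $\|\cdot\|_{j,p}$ and Malliavin matrix $\Gamma_F$. We quote the following from [DKN, Sections 4 and 6], for all $j,p$:

- $\|X(t)\|_{j,p}$ is bounded on $J$.
- $\mathbb E(\det\Gamma_{X(t)})^{-p}$ and the density of $X(t)$ are bounded on $I'$.
- $\mathbb E\|DX(s)-DX(t)\|^p\le C_p\rho(s,t)^p$ on $J$.

In particular, (F1) holds.

### Verification of (F2)

*Step 1: the tail bound (5) holds for $X$.* Let $v$ solve (1) with $b=0$ and $\sigma=\mathrm{Id}$. Each coordinate of $v$ has covariance
$$R(s,t)=\tfrac12\int_{|s_1-t_1|}^{s_1+t_1}p_r(s_2,t_2)\,dr.$$
By (6), $|R(s,s')-R(t,s')|\le C\rho(s,t)^2$. So $v$ satisfies (G1) with $\theta=1$.

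Let $Y$ be the stochastic integral in the mild form of (1). Since $\sigma$ is bounded, each $\Lambda(Y)$ is the terminal value of a continuous martingale with bracket at most $C\operatorname{Var}\Lambda(v)$. Thus Lemma 8 applies to $Y$, with $v$ as the Gaussian field. By Cauchy–Schwarz, the drift term $X-Y$ has increments at most $C\rho(s,t)$. Hence (5) holds for $X$.

*Step 2: a weighted density bound.* Let $F=X(t)$ with $t\in I$, and let $p=d+2$. We claim that for nonnegative $\Phi\in\mathbb D^{1,p}$,
$$\mathbb E[\Phi;\,|F-z|\le r]\le Cr^d\|\Phi\|_{1,p}.\tag{7}$$
We use the Riesz transform argument of Malliavin–Thalmaier and Bally–Caramellino [BC]. For $f\in C_c^\infty$ write $f=\operatorname{div}g$, where $g=c_d\,(x/|x|^d)*f$. Integration by parts gives
$$\mathbb E[\Phi f(F)]=\mathbb E[g(F)\cdot\Theta],\qquad \|\Theta\|_{L^{d+1}}\le C\|\Phi\|_{1,p}.$$
The density of $F$ is bounded, and $(d-1)(d+1)/d<d$. Minkowski's inequality therefore gives $\|g(F)\|_{L^{(d+1)/d}}\le C\|f\|_{L^1}$. Hölder's inequality proves (7).

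*Step 3: conclusion.* Write $O_k=O_k(X,t)$. Chaining and the increment bound for $DX$ give
$$\Big\|\sup_{\rho(s,t)\le r}\|DX(s)-DX(t)\|\Big\|_{L^{2p}}\le Cr.$$
So $O_k(DX,t)$ is bounded in $L^{2p}$, uniformly in $k$. By the rule for differentiating a supremum [N, Proposition 2.1.10], $O_k\in\mathbb D^{1,2p}$ and $\|DO_k\|\le O_k(DX,t)$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $1/2$ and to $1$ above $1$. For $l\ge0$ put
$$\Phi_l=\chi\big(2^{-l}(1+O_m)\big)\,\chi\Big(\frac1{Kn}\sum_{k\in\mathcal K}O_k\Big),$$
omitting the second factor if $n=0$. The norms $\|\Phi_l\|_{1,2p}$ are uniformly bounded. Both $\Phi_l$ and $D\Phi_l$ vanish outside the event
$$\Big\{1+O_m\ge2^{l-1},\ \ \sum_{\mathcal K}O_k\ge Kn/2\Big\}.$$
For $K$ large, (5) and Hölder's inequality give $\|\Phi_l\|_{1,p}\le Ce^{-c4^l-cn}$.

Split the event in (F2) according to the value of $l$ with $2^l\le1+O_m<2^{l+1}$. By (7), its probability is at most
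$$C\sum_{l\ge0}2^{(l-m)d}e^{-c4^l-cn}\le C2^{-md}e^{-cn}.$$

### Verification of (F3)

Let $x=t_2$ and $s=t_1-u\in[16^{-k},2\cdot16^{-k}]$. On the event in (F3), the $\mathcal F_u$-measurable profile $\phi=X(u,\cdot)$ satisfies
$$|\phi(y)-\phi(x)|\le2K2^{-k}(1+4^k|y-x|),\qquad y\in[0,1].\tag{8}$$
By the Markov property of the function-valued solution, we may restart $X$ at time $0$ from a deterministic continuous $\phi$ satisfying (8). We must show that the law of
$$F=2^k(X(s,x)-\phi(x))$$
dominates a fixed multiple of Lebesgue measure on $B(0,K)$. The constants below may depend on $K$, but not on $\phi$, $x$ or $k$.

*Gaussian approximation.* By (6) and (8),
$$\|X(r,y)-\phi(x)\|_{L^2}\le C2^{-k}(1+4^k|y-x|),\qquad r\le s.$$
Define
$$F_0=2^k\int p_s(x,y)(\phi(y)-\phi(x))\,dy+2^k\sigma(\phi(x))v(s,x).$$
This vector is Gaussian. Its mean is bounded, and its covariance lies between $c\,\mathrm{Id}$ and $C\,\mathrm{Id}$. The Itô isometry and (6) give
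$$\mathbb E|F-F_0|^2\le C4^ks^2+C\int_0^s\!\!\int p_r(x,y)^2(1+16^k|y-x|^2)\,dy\,dr\le C4^{-k}.\tag{9}$$

*Derivative bounds.* Let $n_{j,p}$ be the supremum of $\|D^jX(r,y)\|_{L^p}$ over $r\le s$ and $y\in[0,1]$. It is finite [BP; DKN, Section 4]. Differentiating the mild equation gives
$$D^jX(s,x)=A_j+\iint p_{s-r}(x,y)\Big(D^j[\sigma(X(r,y))]\,W(dr,dy)+D^j[b(X(r,y))]\,dr\,dy\Big).$$
Here $A_j$ is a sum of $j$ terms of the form $p_{s-r}(x,y)D^{j-1}[\sigma(X(r,y))]$, where $(r,y)$ is one of the differentiation variables.

We have $\int_0^s\int p_r(x,y)^2\,dy\,dr\asymp s^{1/2}$. Once the lower-order derivatives are bounded, Burkholder's inequality and the chain rule give
$$n_{j,p}\le C_{j,p}\,s^{1/4}(1+n_{j,p}).$$
The constant involves only the bounds on $b,\sigma$ and their derivatives. By induction, $n_{j,p}\le C_{j,p}s^{1/4}$ for small $s$. So any fixed finite collection of the norms $\|F\|_{j,p}$ is uniformly bounded for large $k$.

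For $j=1$, the same equation gives $\|DF-2^kA_1\|_{L^2}\le C2^{-k}$. Ellipticity gives $\|2^ke\cdot A_1\|\ge c$ for every unit vector $e$. Hence, for some $c_1>0$, we have $\mathbb P(\det\Gamma_F<c_1)\to0$ uniformly as $k\to\infty$.

*Comparison of densities.* Put $\Psi=\chi(\det\Gamma_F/c_1)$. Integrating by parts $d+1$ times, localized by $\Psi$, gives
$$|\mathbb E[\Psi e^{i\lambda\cdot F}]|\le C(1+|\lambda|)^{-d-1}.$$
The same bound holds for $\mathbb Ee^{i\lambda\cdot F_0}$. By (9) and $\mathbb E(1-\Psi)\to0$, the two transforms differ by at most $o(1)(1+|\lambda|)$.

By Fourier inversion, the density of the measure $\mathbb E[\Psi;F\in\cdot\,]$ differs uniformly by $o(1)$ from the density of $F_0$. The latter is bounded below on $B(0,K)$. Since $\Psi\le1$, this proves (F3) and Theorem 2. ∎

## 6. SLE

### Notation and standard facts

Put $\beta=1-\kappa/8$ and $\alpha=8/\kappa-1$. Let $H_t$ be the unbounded component of $\mathbb H\setminus\gamma[0,t]$. Let $g_t$ be the Loewner map and $Z_t=g_t-W_t$ the centred map. For $y\in H_t$ set
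$$S_t(y)=\sin\arg Z_t(y),\qquad G_t(y)=\Big(\frac{\operatorname{Im}g_t(y)}{|g_t'(y)|}\Big)^{-\beta}S_t(y)^\alpha.$$
Set both to $0$ for $y\notin H_t$. By Koebe's theorem, $G_t(y)\asymp\operatorname{dist}(y,\partial H_t)^{-\beta}S_t(y)^\alpha$. We use the following facts.

**(S1)** $G_t(z)$ is a nonnegative local martingale. Weighting by $G_t(z)/G_0(z)$ defines two-sided radial SLE $\mathbb P_z^*$, run until it reaches $z$. This law is scale covariant and has the domain Markov property [LW].

**(S2)** If $T$ is a stopping time, $z\in H_T$ and $\operatorname{dist}(z,\partial H_T)\ge2r$, then
$$\mathbb P(\operatorname{dist}(z,\gamma)\le r\mid\mathcal F_T)\le Cr^\beta G_T(z).$$
This is [RZ, Proposition 2.3] for one point, combined with Koebe's theorem.

**(S3)** For each $\varepsilon>0$, the $\mathbb P^*_z$-probability of staying within distance $\varepsilon|z|$ of $L_z=[0,\operatorname{Re}z]\cup[\operatorname{Re}z,z]$ is bounded below, uniformly in $z$ [LZ, Proposition 3.1].

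**(S4)** If $|\gamma|\le R$ on $[0,t]$, then $|Z_t(w)-w|\le5R$ on $H_t$ [RZ, Lemma 2.5].

**(S5)** The probability that $\gamma$ returns to the closed unit disc after reaching radius $x$ is at most $Cx^{-c}$.

For $\kappa\le4$, (S5) is [FL, Theorem 1.1]. For $\kappa>4$, every bounded half-disc is eventually swallowed [RS]. Choose $M$ so that $\mathbb H\cap B(0,6)$ is swallowed before the curve reaches radius $M-5$ with probability at least $1/2$. By (S4) and the Markov property, $\mathbb H\cap B(0,2)$ is swallowed before radius $M^k$ is reached, except with probability $2^{1-k}$. After that the curve cannot return to the unit disc. This proves (S5).

Fix $z$ in a compact subset of $\mathbb H$. Let $r_l=r_02^{-l}$, where $r_0\in[1,2)$ is chosen so that $\operatorname{dist}(z,\gamma)$ has no atom at any $r_l$. Let $B_l$ be the closed disc of radius $r_l$ about $z$, and let $\tau_l$ be its hitting time. We consider only $l\ge l_0$, with $l_0$ fixed so that $B_l\subset\mathbb H$.

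On $\{\tau_l<\infty\}$ the curve almost surely enters the interior of $B_l$, so that interior lies in $H_{\tau_l}$. For $y\ne z$, define $l(y)$ by $r_{l(y)+1}<|y-z|\le r_{l(y)}$.

### Creating and keeping good angles

**Lemma 9.** There are $p,s\in(0,1)$ such that, if $l=l(y)\ge l_0+2$, then
$$\mathbb P_z^*\big(S_t(y)\ge s\text{ from time }\tau_{l-1}\text{ until }z\text{ is reached}\mid\mathcal F_{\tau_{l-2}}\big)\ge p.$$

*Proof.* By (S1) and (S2),
$$\mathbb P^*_z\big(S_{\tau_{l-1}}(z)\le\varepsilon\mid\mathcal F_{\tau_{l-2}}\big)\le\frac{Cr_l^{-\beta}\varepsilon^\alpha\,\mathbb P(\tau_{l-1}<\infty\mid\mathcal F_{\tau_{l-2}})}{G_{\tau_{l-2}}(z)}\le C\varepsilon^\alpha.$$
Fix $\varepsilon$ making this at most $1/2$. On the complementary event, apply $Z_{\tau_{l-1}}$ and rescale so that the image of $z$ has modulus $1$. By Koebe's theorem, the hyperbolic distance between the images of $z$ and $y$ is bounded above and below. So the image pair lies in a fixed compact set of pairs of distinct points of $\mathbb H$.

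It therefore suffices to show that every pair $(z',y')$ of distinct points has a neighbourhood on which $\mathbb P^*_{z'}(\inf_tS_t(y')\ge s)\ge p$, for some $p,s>0$.

Suppose first that $\operatorname{Re}y'\ne\operatorname{Re}z'$. Choose a hull $K$ that avoids $y'$ and contains a neighbourhood of $L_{z'}$ in $\mathbb H$. For nearby pairs, (S3) keeps the curve in $\overline K$ with probability bounded below. On that event $\operatorname{Im}g_t(y')\ge\operatorname{Im}g_K(y')\ge c$ by monotonicity, where $g_K$ is the normalized map of $\mathbb H\setminus K$ onto $\mathbb H$. Also $|Z_t(y')|\le C$ by (S4). So $S_t(y')$ stays bounded below.

Suppose now that $\operatorname{Re}y'=\operatorname{Re}z'$, and run the Loewner flow with $W_t=t$. If the two real parts agreed on a time interval, Loewner's equation would force $\operatorname{Re}Z_t(z')=0$ there. It would then force $W$ to be constant, which is false. So the real parts differ at some small time $t_0$.

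The flow is continuous in the driving function and the initial points. Wiener measure has full support, and the density in (S1) is bounded below near this driving function. So, with probability bounded below, nearby pairs are carried by time $t_0$ into a neighbourhood of the first type, while $S_t(y')$ stays bounded below. The Markov property finishes the proof. ∎

**Lemma 10.** Let $T\ge\tau_l$ be a stopping time with $\gamma(T)\in B_l$ on $\{T<\infty\}$. There is an $\mathcal F_T$-measurable $R\ge1$ such that
$$\mathbb P(T<\infty,\ R>x\mid\mathcal F_{\tau_l})\le Cx^{-c}$$
and, on $\{T<\infty\}$, for all $y\in\mathbb H\setminus B_l$,
$$S_T(y)\ge S_{\tau_l}(y)-CR\Big(\frac{r_l}{|y-z|}\Big)^{1/4}.\tag{10}$$

*Proof.* Write $Z=Z_{\tau_l}$. The point $\gamma(\tau_l)$ is visited for the first time at $\tau_l$, so it corresponds to a single prime end. Hence $Z(B_l)$ is a continuum in $\mathbb H\cup\{0\}$ containing $0$. Put
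$$\lambda=\max_{B_l}|Z|,\qquad R=1\vee\lambda^{-1}\max_{\tau_l\le t\le T}|Z(\gamma(t))|.$$
The tail bound follows from (S5) and the Markov property.

Let $y\in H_{\tau_l}\setminus B_l$, $w=Z(y)$ and $\varepsilon=r_l/|y-z|$. Let $h$ be the probability that Brownian motion from $w$ hits $Z(B_l)$ before $\mathbb R$. We claim that
$$c\,S_{\tau_l}(y)\min(1,\lambda/|w|)\le h\le C\varepsilon^{1/2}.\tag{11}$$
The upper bound is Beurling's estimate in $H_{\tau_l}$.

For the lower bound, put $\lambda'=\min(\lambda,|w|)$. The motion reaches the arc $\{\frac12\lambda'e^{i\phi}:\frac\pi4\le\phi\le\frac{3\pi}4\}$ with probability at least $c\lambda'\operatorname{Im}w/|w|^2$. With probability bounded below, two independent motions from a point of this arc stay in $B(0,\lambda')$ and exit $\mathbb H$ on opposite sides of $0$. One of them must then meet $Z(B_l)$. This proves (11).

Inequality (10) is trivial if $S_{\tau_l}(y)\le\varepsilon^{1/4}$, or if $R\varepsilon^{1/4}$ exceeds a small constant. Otherwise (11) gives $R\lambda/|w|\le CR\varepsilon^{1/4}<1$. By (S4), $|Z_T(y)-w|\le5R\lambda$. So the sine of the argument changes by at most $10R\lambda/|w|$, which gives (10). ∎

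**Proposition 11.** There are $m\in\mathbb N$ and $\delta_1,C>0$ with the following property. Suppose the numbers $l_i=l(y_i)$, $1\le i\le n$, satisfy
$$l_1\ge l_0+2,\qquad l_{i+1}\ge l_i+2m,\qquad L\ge l_n+2m.$$
Then, for every stopping time $\tau$,
$$\mathbb P\Big(\tau<\infty,\ \gamma(\tau)\in B_L,\ \sum_iS_\tau(y_i)\le\delta_1n\Big)\le Cr_L^\beta e^{-\delta_1n}.$$

*Proof.* Let $m\ge2$. The constants below do not depend on $m$.

*Gains.* Let $\mathcal G$ be the number of $i$ with $S_{\tau_{l_i+m}}(y_i)\ge s$. By Lemma 9, under $\mathbb P^*_z$ it dominates a Binomial$(n,p)$ variable. Applying (S2) and (S1) at time $\tau_{l_n+m}$ gives
$$\mathbb P(\tau_L<\infty,\ \mathcal G\le pn/2)\le Cr_L^\beta\,\mathbb P^*_z(\mathcal G\le pn/2)\le Cr_L^\beta e^{-pn/8}.\tag{12}$$

*Losses.* Put $T_l=\tau_{l+1}$ for $l<L$. Put $T_L=\tau$ on $\{\tau<\infty,\ \gamma(\tau)\in B_L\}$, and $T_L=\infty$ otherwise. Let $R_l$ be given by Lemma 10 for $T_l$. For $l_1+m\le l\le L$ define
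$$N_l=\sum_{i:\ l_i+m\le l}\min\big(1,\,CR_l2^{-(l-l_i)/4}\big).$$
Telescoping (10) shows that, on $\{T_L<\infty\}$,
$$\sum_iS_\tau(y_i)\ge s\,\mathcal G-\sum_lN_l.\tag{13}$$

Let $\Delta_l=\min\{l-l_i:l_i+m\le l\}$ and $x=CR_l2^{-\Delta_l/4}$. Then
$$N_l\le\sum_{j\ge0}\min(1,x2^{-jm/2})\le\min\Big(2x,\ 3+\frac2m\log_2^+x\Big).$$
Fix $\vartheta\in(0,1)$ smaller than the tail exponent in Lemma 10. For large $m$, the last display gives $e^{N_l}-1\le Cx^\vartheta$. Hence
$$\mathbb E\big[(e^{N_l}-1)\mathbf 1_{\{T_l<\infty\}}\mid\mathcal F_{\tau_l}\big]\le\eta_l:=C2^{-\vartheta\Delta_l/4}.\tag{14}$$
We have $\Delta_l\ge m$, and each value of $\Delta_l$ occurs at most $n$ times. So $\sum_l\eta_l\le Cn2^{-\vartheta m/4}$.

Expand
$$e^{\sum_lN_l}=\sum_{\mathcal L}\prod_{l\in\mathcal L}(e^{N_l}-1),$$
where $\mathcal L$ ranges over sets of indices. For each $\mathcal L$, condition successively at the times $\tau_l$ and $T_l$, $l\in\mathcal L$. At these indices use (14). Between them use the consequences of (S2)
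$$\mathbb P(\tau_l<\infty)\le Cr_l^\beta,\qquad \mathbb P(\tau_{l'}<\infty\mid\mathcal F_{\tau_{l+1}})\le C(r_{l'}/r_l)^\beta\quad(l'>l).$$
The radii telescope. So the term indexed by $\mathcal L$ has expectation at most $Cr_L^\beta\prod_{l\in\mathcal L}(C\eta_l)$ on $\{T_L<\infty\}$. Therefore
$$\mathbb E\big[e^{\sum_lN_l};T_L<\infty\big]\le Cr_L^\beta\exp(Cn2^{-\vartheta m/4}).$$
Choose $m$ so large that the last exponent is at most $spn/8$. Then
$$\mathbb P\Big(T_L<\infty,\ \sum_lN_l\ge spn/4\Big)\le Cr_L^\beta e^{-spn/8}.$$
With (12) and (13), this proves the proposition for $\delta_1=sp/8$. ∎

### Proof of Theorem 3

*Lower bound.* Let $x,y\in D$ and let $r$ be small. By [RZ, Proposition 2.3 and Theorem 4.3], the curve comes within $r$ of $x$ with probability at least $cr^\beta$. It comes within $r$ of both points with probability at most $Cr^{2\beta}|x-y|^{-\beta}$.

For a probability measure $\mu$ on $A$, apply the second moment inequality to $\mu\{x:\operatorname{dist}(x,\gamma)\le r\}$. This gives $\mathbb P(\operatorname{dist}(A,\gamma)\le r)\ge c/I_\beta(\mu)$. The trace is closed by transience [RS], so we may let $r\to0$.

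*Upper bound.* Assume that $A$ lies in a small square $Q_0$. Let $\tau$ be the hitting time of $A$, let $E=\{\tau<\infty\}$, and let $\xi=\gamma(\tau)$. For squares of positive mass set
$$w(Q)=\frac1{\nu(Q)}\int_QS_\tau(y)^\alpha\,\nu(dy).$$
Condition (a) of Lemma 5 follows from (S2).

Since $\beta>0$ and $\xi\in\partial H_\tau$, summing a geometric series gives
$$\sum_{Q\ni\xi}a(Q)w(Q)\le C\int_{H_\tau}|y-\xi|^{-\beta}S_\tau(y)^\alpha\,\nu(dy)\le C\int G_\tau\,d\nu.$$
By (S1), $\mathbb E[G_\tau(y);E]\le G_0(y)\le C$. This proves (b).

For (c), take a balanced chain $Q_1\supsetneq\dots\supsetneq Q_n$. By (a), we may assume that $n$ is large. Let $z$ be the centre of $Q_n$, and let $L$ be the largest integer with $Q_n\subset B_L$.

With $j=\lceil2/\beta\rceil$, balance gives $\nu(Q_{i+j})\le\nu(Q_i)/2$. For $i=j,2j,\dots$ with $i+j\le n$, sample a point $y_i$ from $\nu$ conditioned on $Q_i\setminus Q_{i+j}$, independently of $\gamma$.

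We claim that each value of $l(y_i)$ occurs a bounded number of times. The annulus $\{y:l(y)=l\}$ meets boundedly many dyadic squares of side $2^{-l-2}$, and none of these contains $z$. All points of one such square have the same smallest common dyadic ancestor with $z$. That ancestor is different for different $y_i$. This proves the claim.

Also $l_0+2\le l(y_i)\le L+2$, because $Q_0$ is small and $y_i\notin Q_n$. So every realization of the sample contains at least $c_1n$ points satisfying the hypotheses of Proposition 11.

Suppose $\sum_iw(Q_i)<\delta n$. By Jensen's inequality, the mean of $\sum_iS_\tau(y_i)$ over the sample is at most $2\delta^{1/(\alpha\vee1)}n$. For small $\delta$, Markov's inequality shows that $\sum_iS_\tau(y_i)\le\delta_1c_1n$ with sampling probability at least $1/2$. Fubini's theorem and Proposition 11 now give
$$\mathbb P\Big(\xi\in Q_n,\ \sum_iw(Q_i)<\delta n\Big)\le C\ell(Q_n)^\beta e^{-\delta_1c_1n}.$$
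This is (c), and Lemma 5 completes the proof. ∎

### Proof of Corollary 4

We follow Peres [Pe]. Let $\pi$ be the natural map from the rays of the dyadic tree onto a closed square containing $D$. Let $\Pi_\beta$ be the set of rays that survive percolation with parameter $2^{-\beta}$. For every closed set $F$ of rays,
$$\mathbb P(\Pi_\beta\cap F\neq\emptyset)\asymp\operatorname{Cap}_\beta(\pi F)$$
by [Ly, PP].

Put $\beta_i=1-\kappa_i/8$. By Theorem 3 and conditioning, we may replace the sets $\pi^{-1}\gamma_i$ one at a time by independent sets $\Pi_{\beta_i}$. Each replacement changes the probability of a common point in $\pi^{-1}A$ by a bounded factor. The intersection $\bigcap_i\Pi_{\beta_i}$ has the law of $\Pi_{\sum\beta_i}$, which proves the estimate. Finally, a square has positive $\beta$-capacity exactly when $\beta<2$. ∎
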